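\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\alph{enumi})}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\sG{{\mathcal G}}
\newcommand\sH{{\mathcal H}}
\newcommand\sD{{\mathcal D}}
\newcommand\sE{{\mathcal E}}
\newcommand\sS{{\mathcal S}}
\newcommand\bub{{\mathsf B}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Stab{\mathrm{Stab}}
\newcommand\spn{\mathrm{span}}
\newcommand\pr{\mathrm{pr}}
\newcommand\om{\omega}
\newcommand\si{\sigma}
\newcommand\g{\gamma}
\newcommand\Ga{\Gamma}
\newcommand\eps{\epsilon}
\newcommand\oo{\infty}
\newcommand\pd{\partial}

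\title{Self-avoiding polygons on amenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Self-avoiding walk, polygon, connective constant, amenability, sub-ballisticity, height function, unimodularity}
\subjclass[2020]{05C30, 82B41, 60K35}

\begin{document}

\begin{abstract}
Hammersley showed in 1961 that polygons and self-avoiding walks on $\ZZ^d$ have the same exponential growth rate, and he asked which other graphs share this property. We prove that every one-ended, amenable, quasi-transitive graph does so. We prove also that, on a transient graph, every unimodular height function varies sublinearly along a random self-avoiding walk. It follows that the walk is sub-ballistic on all quasi-transitive graphs with polynomial growth of degree at least three, and on the lamplighter group. In the proofs, reversal of walks and mass transport take the place of lattice symmetries.
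\end{abstract}

\maketitle

\section{Introduction, and summary of results}

Many properties of a random process on a homogeneous graph $G$ are decided by whether or not $G$ is amenable. The model result is Kesten's criterion: closed walks have the same exponential growth rate as all walks exactly when $G$ is amenable. It is natural to seek its counterpart for self-avoiding walks (SAWs). The growth rate of the number of SAWs is the \emph{connective constant} $\mu(G)$, and that of the number of cycles, or polygons, will be called the \emph{polygon constant} $\pi(G)$. Hammersley \cite{H61} proved that $\pi(\ZZ^d)=\mu(\ZZ^d)$ for $d\ge2$, and asked for the properties of a `crystal' that ensure such an equality. See \cite{MS} for the general theory.

Our main result (Theorem \ref{thm:poly}) states that
\begin{equation}\label{eq:main}
\pi(G)=\mu(G)\quad\text{for every one-ended, amenable, quasi-transitive $G$.}
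\end{equation}
The only amenable graphs left out are those of linear growth, where equality fails already for the ladder.

The closest earlier result is due to Grimmett \cite{Gr}. He proved that $\pi=\mu$ when $G$ has both sub-exponential growth and a `square graph height function', the latter being a certain action of $\ZZ^2$. Both assumptions are removed in \eqref{eq:main}, which applies for example to solvable groups of exponential growth and to the Grigorchuk group. In the other direction, $\pi<\mu$ has been proved for regular hyperbolic tessellations \cite{MW,Pan}, for non-unimodular transitive graphs \cite{Hut}, and for transitive graphs with infinitely many ends \cite{LLP}. It is expected for all non-amenable transitive graphs (see \cite{Gr}), a question that we do not address.

By an observation of Panagiotis \cite{Pan}, the inequality $\pi<\mu$ forces a uniformly random SAW to have positive speed. Our second result goes beyond \eqref{eq:main} by showing, for many graphs, that positive speed is exponentially unlikely. Duminil-Copin and Hammond \cite{DCH} proved this `sub-ballisticity' for $\ZZ^d$, and noted that their proof extends to lattices with symmetry. Quantitative versions have since been found for the hexagonal lattice \cite{KP} and for $\ZZ^d$ \cite{APPP}. We show in Theorem \ref{thm:height} that every unimodular height function on a transient graph is sub-ballistic, with no assumption of reflection or rotation symmetry. This implies sub-ballisticity in the graph metric whenever $G$ has polynomial growth of degree at least three (Theorem \ref{thm:nil}). It also confirms, for unimodular $G$ of superlinear growth, Benjamini's suggestion \cite[Sect.\ 3]{Ben} that SAW on $G\times\ZZ$ is sub-ballistic in the $\ZZ$ direction. These results are not quantitative, and we have not been able to extend them to quadratic growth.

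The starting point is an idea of Grimmett and Li \cite{GL}. They extended the bridge decomposition of Hammersley and Welsh \cite{HW} by replacing a coordinate with a height function, and the reflection of a walk with its \emph{reversal}, the counts being controlled by mass transport. In the proof of \eqref{eq:main}, bridges deal with polynomial growth. For faster growth, reversal and mass transport allow us to treat long SAWs as the steps of a doubly stochastic chain inside a well chosen F\o lner set. In the proof of Theorem \ref{thm:height}, the unfolding of \cite{GL} is run backwards: we \emph{fold} bridges, and obtain more bridges than can exist.

Section \ref{sec:not} collects notation and known facts. The theorems are stated, with examples, in Sections \ref{sec:poly} and \ref{sec:height}. Theorem \ref{thm:poly} is proved in Sections \ref{sec:pf1} and \ref{sec:pf2}, and Theorem \ref{thm:height} in Section \ref{sec:pf3}.

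\section{Notation and background}\label{sec:not}

Write $\sG$ for the class of infinite, connected, locally finite, simple graphs $G=(V,E)$ that are \emph{quasi-transitive}, meaning that $\Aut(G)$ has finitely many orbits on $V$. The graph-distance is $d$, and the maximum degree is $\delta$. The edge-boundary of $A\subseteq V$ is $\pd A$, and $G$ is \emph{amenable} if $|\pd A|/|A|$ has infimum $0$ over finite non-empty $A$. We call $G$ \emph{transient} if simple random walk on $G$ is transient. The letters $c$, $C$ denote positive constants that may change from line to line.

A walk $\om=(\om_0,\dots,\om_n)$ has length $|\om|=n$, and is a SAW if its vertices are distinct. Let $\si_n(x)$ count the $n$-step SAWs from $x$, let $\PP_{n,x}$ be the uniform measure on them, and put $\si_n=\max_x\si_n(x)$. By \cite{H57}, there is $\mu=\mu(G)\ge1$ with
\begin{equation}\label{eq:mu}
\si_n\ge\mu^n,\qquad \si_n(x)=\mu^ne^{o(n)},\quad x\in V.
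\end{equation}
We call $t$ a \emph{cut time} of a walk $w$ if $w_a\ne w_b$ whenever $a\le t\le b$ and $a<b$. Chronological loop-erasure acts separately on the two sides of a cut time. In particular, it leaves intact any subwalk all of whose times are cut times.

Let $\sH\le\Aut(G)$ act quasi-transitively, and let $O=\sH o$ be an orbit. Fix $R\ge1$ such that every vertex is within distance $R$ of $O$. Let $X$ be the graph on $O$ in which distinct $x$, $y$ are adjacent when $d(x,y)\le 2R+1$. It is transitive and quasi-isometric to $G$, and $d_X\le d\le(2R+1)d_X$ on $O$.

The group $\sH$ is \emph{unimodular} if $|\Stab_xy|=|\Stab_yx|$ for all $x$, $y$ in a common orbit. The mass transport principle \cite[Sect.\ 8.2]{LP} then states that
\begin{equation}\label{eq:mtp}
\sum_{y\in O}f(x,y)=\sum_{y\in O}f(y,x),\qquad x\in O,
\end{equation}
for every $f:O^2\to[0,\oo]$ that is invariant under the diagonal action of $\sH$. If $G$ is amenable, every quasi-transitive $\sH$ is unimodular (\cite{SW}, \cite[Exer.\ 8.30]{LP}).

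We shall use three facts about volume growth.

(A) For $G\in\sG$, either the balls of radius $r$ have volume of order $r^D$ for some integer $D\ge1$ (\emph{polynomial growth of degree $D$}), or they have volume at least $c_Dr^D$ for every $D$ (\emph{superpolynomial growth}). The graph is recurrent if and only if it has polynomial growth of degree $1$ or $2$. See \cite[Sect.\ 5]{Woe}.

(B) If $G\in\sG$ has polynomial growth, there exist a finite-index subgroup $\sH_0\le\Aut(G)$, a homomorphism $\phi$ from $\sH_0$ onto a finitely generated, torsion-free, nilpotent group $\Ga$, and a quasi-isometry $\pr:V\to\Ga$ such that
$$
\pr(\alpha x)=\phi(\alpha)\,\pr(x),\qquad \alpha\in\sH_0,\ x\in V.
$$
Indeed, Trofimov's theorem \cite{Tr}, applied to $X$, partitions an orbit of $\Aut(G)$ into finite blocks on which $\Aut(G)$ induces a finitely generated, virtually nilpotent group with finite stabilizers. Take for $\Ga$ a torsion-free nilpotent subgroup of finite index, and for $\sH_0$ its pre-image. Then $\phi$ is trivial on vertex-stabilizers, and we may set $\pr(\alpha x_i)=\phi(\alpha)$ for orbit representatives $x_i$. If $G$ is one-ended then $\Ga$ is not cyclic, and if $D=3$ then $\Ga\cong\ZZ^3$ by the Bass--Guivarc'h formula.

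(C) If the balls of a connected, locally finite, transitive graph have volume at least $cr^D$, then $|\pd A|\ge c'|A|^{1-1/D}$ for all finite non-empty $A$. See \cite{CSC} and \cite[Lemma 10.46]{LP}.

The next lemma is a form of Nash's classical argument \cite{Nash}. A proof is included because we need products of different matrices.

\begin{lemma}\label{lem:nash}
Let $Y$ be a finite or infinite graph with degrees at most $\Delta$, such that $|\pd A|\ge\kappa|A|^{1-1/D}$ for all finite $A$ with $0<|A|\le\frac12|Y|$. Let $q>0$. Call a doubly stochastic matrix $Q$ on $Y$ \emph{diffusive} if $Q(x,x)\ge q$ for all $x$, and $Q(x,y)+Q(y,x)\ge q$ for all adjacent $x$, $y$. If $T$ is a product of doubly stochastic matrices, of which at least $t\ge1$ are diffusive, then
$$
T(x,y)\le C\bigl(t^{-D/2}+|Y|^{-1}\bigr),\qquad C=C(\Delta,\kappa,D,q).
$$
\end{lemma}

\begin{proof}
Let $f$ be a probability vector and $u=\|f\|_2^2$, and let $e(f)$ be the sum of $(f(x)-f(x'))^2$ over the edges of $Y$. For doubly stochastic $Q$,
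$$
\|f\|_2^2-\|fQ\|_2^2=\tfrac12\sum_{y,x,x'}Q(x,y)Q(x',y)\bigl(f(x)-f(x')\bigr)^2 .
$$
This is non-negative, and is at least $q^2e(f)$ if $Q$ is diffusive. Suppose $u\ge8/|Y|$. The function $g=(f-u/4)_+$ has support of size at most $4/u\le\frac12|Y|$, and $\|g\|_2^2\ge u/2$. By Cheeger's inequality,
$$
e(f)\ge e(g)\ge\frac{\kappa^2(u/4)^{2/D}}{2\Delta}\|g\|_2^2\ge cu^{1+2/D}.
$$
Hence the squared norm is at most $Ck^{-D/2}+8/|Y|$ after $k\ge1$ diffusive factors. The same holds for the transposed matrices. For $t\ge2$, write $T=T_1T_2$ with at least $\lfloor t/2\rfloor$ diffusive factors in each part, and apply the Cauchy--Schwarz inequality. The case $t=1$ is trivial.
\end{proof}

\section{Polygons and the polygon constant}\label{sec:poly}

For $G\in\sG$, let $p_n$ be the maximum over $x\in V$ of the number of $n$-cycles through $x$, and define
$$
\pi=\pi(G)=\limsup_{n\to\oo}p_n^{1/n}.
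$$
The maximum is taken because a given vertex of a non-transitive graph may lie on no cycle. Evidently $\pi\le\mu$.

\begin{theorem}[Polygon theorem]\label{thm:poly}
If $G\in\sG$ is amenable and one-ended, then $\pi(G)=\mu(G)$.
\end{theorem}

The theorem covers every Cayley graph of a finitely generated amenable group that is not virtually cyclic. The following examples lie outside the scope of \cite{Gr}.
\begin{enumerate}
\item The \emph{lamplighter groups} $\ZZ_2\wr\ZZ^d$ and the \emph{Baumslag--Solitar groups} $\mathrm{BS}(1,m)$, $m\ge2$, have exponential growth.
\item The \emph{Grigorchuk group} has sub-exponential growth, but its standard Cayley graph has no graph height function \cite{GLa}.
\end{enumerate}

The proof is by contradiction, and the assumption $\pi<\mu$ enters only through the following lemma. It is essentially due to Panagiotis \cite{Pan}, and has a precursor in \cite{H61}.

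\begin{lemma}\label{lem:pan}
Let $G\in\sG$ satisfy $\pi<\mu$. There exist $z>1/\mu$ and $C<\oo$ such that
\begin{equation}\label{eq:pan}
\sum_{\om}z^{|\om|}\le e^{C(r+1)},\qquad x\in V,\ r\ge0,
\end{equation}
where the sum is over all SAWs from $x$ that end within distance $r$ of $x$.
\end{lemma}

\begin{proof}
Choose $z$ with $z\pi<1<z\mu$, and let $g(x,y)$ be the sum of $z^{|\om|}$ over SAWs from $x$ to $y$. For adjacent $y'$, $y$, we have $g(y',y)\le A:=z+\sum_{n\ge3}p_nz^{n-1}<\oo$. A SAW from $x$ to $y$ either visits $y'$ or may be extended to $y'$. Hence $g(x,y)\le(A+z^{-1})g(x,y')$, and so $g(x,y)\le(A+z^{-1})^{d(x,y)}$. Now sum over $y$.
\end{proof}

\section{Height functions and sub-ballisticity}\label{sec:height}

\begin{definition}
A \emph{height function} on $G\in\sG$ consists of a map $h:V\to\ZZ$ and a quasi-transitive group $\sH\le\Aut(G)$ such that, for each $\alpha\in\sH$, the quantity $h(\alpha x)-h(x)$ does not depend on $x$. It is \emph{unimodular} if $\sH$ is unimodular.
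\end{definition}

These are the graph height functions of \cite{GL}, except that we do not require each vertex to have a higher and a lower neighbour. Let $J$ be the largest height difference across an edge. The \emph{gain} of a walk is its final height minus its initial height, and its \emph{span} is its greatest height minus its least.

\begin{theorem}[Sub-ballisticity of heights]\label{thm:height}
Let $(h,\sH)$ be a unimodular height function on a transient graph $G\in\sG$. For $v>0$, there exists $c>0$ such that, for all large $n$,
\begin{equation}\label{eq:span}
\PP_{n,x}\bigl(\spn(\om)\ge vn\bigr)\le e^{-cn},\qquad x\in V.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:nil}
Let $G\in\sG$ have polynomial growth of degree $D\ge3$. For $v>0$, there exists $c>0$ such that, for all large $n$,
\begin{equation}\label{eq:dist}
\PP_{n,x}\Bigl(\max_td(x,\om_t)\ge vn\Bigr)\le e^{-cn},\qquad x\in V.
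\end{equation}
\end{theorem}

We give three applications.
\begin{enumerate}
\item Theorem \ref{thm:nil} applies to every connected \emph{periodic graph} in three or more dimensions, and to every Cayley graph of the \emph{Heisenberg group}.
\item Let $G$ be transitive with superlinear growth, and let $\Aut(G)$ be unimodular. The \emph{product} $G\times\ZZ$ is transient, and Theorem \ref{thm:height} applies to its second coordinate with $\sH=\Aut(G)\times\ZZ$.
\item On any Cayley graph of the \emph{lamplighter group} $\ZZ_2\wr\ZZ$, the position of the lamplighter is a unimodular height function. A walk $\om$ alters lamps only in an interval of length $\spn(\om)+C$, so that $d(\om_0,\om_t)\le C(1+\spn(\om))$. Thus \eqref{eq:dist} holds on these graphs of exponential growth.
\end{enumerate}

\begin{remark}
Inequality \eqref{eq:span} fails for the horocyclic height on a regular tree of degree at least three, which is not unimodular. It fails also for the ladder, which is recurrent. We expect it to hold for quadratic growth.
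\end{remark}

Let $\si_n(h,v)$ be the maximum over $x$ of the number of $n$-step SAWs from $x$ with gain at least $vn$. We call $h$ \emph{ballistic} if
\begin{equation}\label{eq:ball}
\limsup_{n\to\oo}\si_n(h,v)^{1/n}=\mu
\end{equation}
for some $v>0$. An $n$-step SAW with span at least $vn$ has a subwalk, of length at least $vn/J$, whose gain is at least $vn$ in absolute value. By cutting at the ends of this subwalk and using \eqref{eq:mu}, we see that
\begin{equation}\label{eq:neither}
\text{\eqref{eq:span} holds for all $v>0$ if neither $h$ nor $-h$ is ballistic.}
\end{equation}

Given an orbit $O=\sH o$, a \emph{bridge} is a SAW with both endvertices in $O$, whose first vertex is its unique lowest and whose last vertex is its unique highest. Concatenations of bridges are bridges. A bridge of positive length is \emph{irreducible} if it is not the concatenation of two such bridges. Every bridge factorizes uniquely into irreducible ones.

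Ballisticity is unaffected if we multiply $h$ by a positive integer and add an $\sH$-invariant integer-valued function. We call this \emph{normalizing} $h$.

\begin{proposition}\label{prop:renew}
Let $(h,\sH)$ be a ballistic height function on $G\in\sG$. We may normalize $h$ and choose $o$ so that
\begin{equation}\label{eq:kesten}
\sum_\g\mu^{-|\g|}=1,\qquad\sum_\g|\g|\mu^{-|\g|}<\oo,
\end{equation}
where the sums are over the irreducible bridges from $o$.
\end{proposition}

On $\ZZ^d$, the equality in \eqref{eq:kesten} is Kesten's relation \cite{Kes}. The plan of deducing a finite mean from ballisticity, and then contradicting it, is that of \cite{DCH}. Both steps are carried out differently here.

In the setting of (B), each homomorphism $\psi:\Ga\to\ZZ$ gives a height function $(\psi\circ\pr,\sH_0)$.

\begin{proposition}\label{prop:nil}
Let $G\in\sG$ have polynomial growth. If none of the height functions $\psi\circ\pr$ is ballistic, then \eqref{eq:dist} holds for all $v>0$.
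\end{proposition}

Graphs of polynomial growth are amenable, so $\sH_0$ is unimodular. A height function satisfying \eqref{eq:span} for all $v$ is not ballistic. Theorem \ref{thm:nil} therefore follows from Theorem \ref{thm:height} and Proposition \ref{prop:nil}. We close the section with the proofs of the two propositions.

\begin{proof}[Proof of Proposition \ref{prop:renew}]
\emph{Step 1: normalization.}
Since $h$ is unbounded, some walk of positive gain has its endvertices in a common orbit. Let $(x_0,\dots,x_k)$ be a shortest such walk. Then $x_0,\dots,x_{k-1}$ lie in distinct orbits. For suppose $x_j=\alpha x_i$ with $i<j<k$. If $h(x_i)\ne h(x_j)$, the subwalk between them, or its reversal, is a shorter example. Otherwise $\alpha$ preserves $h$, and $(x_0,\dots,x_i,\alpha^{-1}x_{j+1},\dots,\alpha^{-1}x_k)$ is a shorter example.

We may therefore multiply $h$ by $k$, and add a constant on each orbit, so that the $h(x_i)$ form an increasing arithmetic progression. With $o=x_0$, this walk is a bridge. By concatenating its images, we obtain bridges of arbitrarily large span starting, or ending, at any vertex of $O$.

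\emph{Step 2: steep walks.}
Let $v_*\in(0,J]$ be the supremum of the $v$ satisfying \eqref{eq:ball}. Put $\theta=v_*/(6J)$, and choose $\eta\in(0,v_*/2)$ with $2(2+J)\eta/v_*<\theta/5$. Divide an $n$-step SAW into $m=\lfloor n/K\rfloor$ segments of length $K$ and a remainder. A segment is \emph{fast} if its gain is at least $(v_*+\eta)K$, and \emph{slow} if its gain is less than $v_*K/2$.

By the definition of $v_*$, we have $\si_K(h,v_*+\eta)\le\si_Ke^{-cK}$ for large $K$, with $c$ independent of $K$. The number of SAWs from a given vertex with at least $\eta m$ fast segments is thus at most $\delta^K(2\si_Ke^{-c\eta K})^m$. Fix $K$ so large that this has growth rate less than $\mu$. Along some sequence of values of $n$, there are then $\mu^ne^{-o(n)}$ SAWs from a common vertex that have gain at least $(v_*-\eta)n$ and fewer than $\eta m$ fast segments.

The proportion $s$ of slow segments in such a SAW satisfies
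$$
v_*-\eta\le\tfrac12sv_*+(1-s)(v_*+\eta)+\eta J+o(1),
$$
so that $s\le\theta/5$ for large $n$. Call a time $jK$ \emph{regular} if every run of consecutive segments that starts or ends at $jK$ has a proportion at most $\theta$ of slow segments. By the one-sided Hardy--Littlewood maximal inequality, at most $2sm/\theta$ times $jK$ are not regular. Hence there are at least $n/(3K)$ regular times.

Such a run gains at least $(1-\theta)v_*/2-\theta J\ge v_*/4$ per step. With $a=v_*/4$ and $b=2JK$, the subwalk $(\om_0,\dots,\om_l)$ between two regular times is therefore \emph{steep}, in the sense that
\begin{equation}\label{eq:steep}
h(\om_t)-h(\om_0)\ge at-b,\qquad h(\om_l)-h(\om_{l-t})\ge at-b,\qquad0\le t\le l.
\end{equation}

Let $z=e^{-\eps}/\mu$ with $0<\eps<1/(3K)$. Let $S(z)$ be the maximum over $x$ of the sum of $z^{|\om|}$ over steep SAWs from $x$. Cutting the above SAWs at $k=\lfloor\eps n\rfloor$ regular times, in all possible ways, gives
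$$
\mu^ne^{-o(n)}z^n\Bigl(\frac1{3K\eps}\Bigr)^k\le\Bigl(\sum_j\si_jz^j\Bigr)^2S(z)^{k-1}.
$$
Take $k$th roots and let $n\to\oo$ to obtain
\begin{equation}\label{eq:Slower}
S(z)\ge\frac1{3eK\eps}.
\end{equation}

\emph{Step 3: from steep walks to bridges.}
For each $x\in V$, fix a \emph{prefix}: a bridge of span exceeding $b+2RJ$, followed by a path of length at most $R$ that ends at $x$. Fix likewise a \emph{suffix}: a path of length at most $R$ from $x$, followed by such a bridge. We may take their lengths to be bounded.

Attach a prefix and a suffix to a steep SAW $\om$ of length $l$. By \eqref{eq:steep}, the resulting walk is lowest only at its start and highest only at its end, so its loop-erasure is a bridge. Let $t_0=(b+RJ)/a$. The prefix can meet $\om$ only at times $t\le t_0$, the suffix can meet it only at times $t\ge l-t_0$, and the two are disjoint if $l>2t_0$. The bridge therefore differs from $\om$ only in initial and final portions of bounded length. For given $\om_0$, this map is boundedly many-to-one.

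Let $I(z)$ be the generating function of irreducible bridges from $o$. That of all bridges is finite, since $z<1/\mu$, and it equals $1/(1-I(z))$. We have shown that $S(z)\le C/(1-I(z))$, with $C$ independent of $\eps$. By \eqref{eq:Slower},
$$
0<1-I(e^{-\eps}/\mu)\le C\eps .
$$
Letting $\eps\downarrow0$ gives $I(1/\mu)=1$. Dividing by $\eps$ and using monotone convergence gives the second part of \eqref{eq:kesten}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nil}]
The group $\mathrm{Hom}(\Ga,\ZZ)$ is finitely generated. By \eqref{eq:neither}, it suffices to prove the following for a finitely generated nilpotent group $\Ga$ with word length $|\cdot|$. Consider paths $(g_0=1,g_1,\dots,g_n)$ with uniformly bounded steps, indexed by a sequence of values $n\to\oo$. If $\max_t|\psi(g_t)|=o(n)$ for every $\psi$, then $\max_t|g_t|=o(n)$.

We use induction on the nilpotency class $k$, the abelian case being clear. Let $k\ge2$, and let $Z$ be the last non-trivial term of the lower central series. It is central, and its own word length $\|\cdot\|$ is such that $1+\|\zeta\|$ is comparable to $(1+|\zeta|)^k$ for $\zeta\in Z$; see \cite[Chap.\ 14]{DK}.

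Fix $m$, and write $g_t$ as a product of $m$ increments of the path, each over at most $\lceil n/m\rceil$ steps. By the claim for $\Ga/Z$, the $i$th increment equals $\zeta_ie_i$ with $\zeta_i\in Z$ and $|e_i|=o(n)$, uniformly in $t$. For large $n$, we have $|\zeta_i|\le Cn/m$, whence $\|\zeta_1\cdots\zeta_m\|\le Cm(n/m)^k$. Therefore $|g_t|\le Cnm^{-1/2}+o(n)$, where $C$ does not depend on $m$. Let $m\to\oo$.
\end{proof}

\section{Proof of Theorem \ref{thm:poly}: the case of polynomial growth}\label{sec:pf1}

Propositions \ref{prop:renew} and \ref{prop:nil} allow us to use the parallel tubes of Hammersley \cite{H61} and Grimmett \cite{Gr} without further assumptions on $G$.

Suppose $\pi<\mu$, and let $z$ be as in Lemma \ref{lem:pan}. At most $z^{-n}e^{C(vn+1)}$ of the $n$-step SAWs from $x$ end within distance $vn$ of $x$. Thus \eqref{eq:dist} fails for small $v$, and some $h=\psi\circ\pr$ is ballistic by Proposition \ref{prop:nil}. Normalize it as in Proposition \ref{prop:renew}.

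By \eqref{eq:kesten}, the sum of $\mu^{-|\om|}$ over all bridges from $o$ diverges. Since $z\mu>1$ and $G$ has polynomial growth, there exist $n\ge1$ and $\alpha\in\sH_0$ such that the number $b$ of $n$-step bridges from $o$ to $\alpha o$ satisfies $bz^n\ge2$. By concatenating their images under $1,\alpha,\dots,\alpha^{m-1}$, we obtain $b^m$ bridges from $o$ to $\alpha^mo$. All of these stay within distance $n$ of $\{\alpha^io:i\in\ZZ\}$.

Since $\Ga$ is not cyclic, $\ker\psi$ is a non-trivial normal subgroup of the nilpotent group $\Ga$. It therefore contains a central element $\phi(\beta)\ne1$, which has infinite order. The automorphism $\beta$ preserves heights, while $\alpha$ increases them. Hence the elements $\phi(\alpha)^i\phi(\beta)^j$, for $(i,j)\in\ZZ^2$, are distinct.

By (B), the distance $d(\alpha^io,\beta^j\alpha^{i'}o)$ is comparable, up to additive constants, to the word length of $\phi(\alpha)^{i'-i}\phi(\beta)^j$. We may thus fix $j$, and then $l$, such that
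$$
d(\alpha^io,\beta^j\alpha^{i'}o)>2n\quad\text{for all }i,i',\qquad d(\alpha^mo,\beta^j\alpha^mo)\le l\quad\text{for all }m.
$$

Take two of the $b^m$ bridges, $\om$ and $\om'$. Then $\om$ and $\beta^j\om'$ are disjoint. Follow $\om$, then a geodesic to $\beta^j\alpha^mo$, and then the reversal of $\beta^j\om'$. The geodesic descends by at most $lJ$, so it can meet only the last $k=lJ+1$ of the $m$ constituents of either bridge. Keep these constituents fixed, vary the others, and erase loops. This yields $b^{2(m-k)}$ distinct SAWs from $o$ to $\beta^jo$, each of length $2nm+O(1)$. Their total $z$-weight is at least $c4^m$, which contradicts \eqref{eq:pan} for large $m$.\qed

\section{Proof of Theorem \ref{thm:poly}: the case of superpolynomial growth}\label{sec:pf2}

We now take $\sH=\Aut(G)$, which is unimodular. The aim is to construct many SAWs with both endvertices in a finite set $F$, and with length far exceeding the diameter of $F$. We need $F$ to have small boundary and also to look high-dimensional from within. That minimizers of the isoperimetric ratio are well connected is an idea found in Le Coz and Gournay \cite[Sect.\ 3]{LG}. We use a weighted version.

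\begin{lemma}\label{lem:folner}
There exist $\kappa,C>0$ with the following property. For each $\eta>0$, there is a finite non-empty $F\subseteq O$ such that, in the graph $X$:
\begin{enumerate}
\item $|\pd F|\le\eta|F|$,
\item each $A\subseteq F$ with $|A|\le\frac12|F|$ is joined to $F\setminus A$ by at least $\kappa|A|^{5/6}$ edges,
\item $F$ has diameter at most $C|F|^{1/6}$.
\end{enumerate}
Moreover, $|F|\to\oo$ as $\eta\to0$.
\end{lemma}

\begin{proof}
By (C), we have $|\pd A|\ge c|A|^{11/12}$ in $X$, so the last claim follows from (a). By amenability, there is a finite $F_0$ with $|\pd F_0|\le\frac12\eta|F_0|$. The function $w(t)=2-t^{-1/12}$ increases from $1$ to $2$ on $[1,\oo)$. Let $F$ minimize $w(|A|)|\pd A|/|A|$ over non-empty $A\subseteq F_0$. Then (a) holds.

For every non-empty $A\subseteq F$,
\begin{equation}\label{eq:min}
\frac{|A|}{|F|}|\pd F|\le\frac{w(|A|)}{w(|F|)}|\pd A|\le|\pd A|.
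\end{equation}
Let $|A|\le\frac12|F|$, and apply \eqref{eq:min} to $F\setminus A$ and then to $A$. Twice the number of edges between these two sets is
\begin{align*}
|\pd A|+|\pd(F\setminus A)|-|\pd F|&\ge|\pd A|-\frac{|A|}{|F|}|\pd F|\\
&\ge|\pd A|\Bigl(1-\frac{w(|A|)}{w(2|A|)}\Bigr)\ge c|\pd A|\,|A|^{-1/12},
\end{align*}
and (b) follows. By (b), the volumes $v_r$ of the balls about a vertex of the graph induced on $F$ satisfy $v_{r+1}\ge v_r+cv_r^{5/6}$ while $v_r\le\frac12|F|$. They exceed $\frac12|F|$ by radius $C|F|^{1/6}$, and (c) follows.
\end{proof}

Suppose $\pi<\mu$, and let $z$ be as in Lemma \ref{lem:pan}. We shall choose a small $\eps\in(0,\frac14)$, then a large integer $L$, and finally a small $\eta$. Constants in this section depend on $G$ and $z$ only. With $F$ as in Lemma \ref{lem:folner}, put
$$
s=\lceil\eps L\rceil,\qquad r=\lceil L^{3/4}\rceil,\qquad\rho=R+(2R+1)r,\qquad M=\lceil|F|^{1/3}\rceil.
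$$

An $L$-step SAW $\om$ is called \emph{taut} if
$$
d(\om_0,\om_t)>2\rho\quad\text{and}\quad d(\om_{L-t},\om_L)>2\rho,\qquad s\le t\le L.
$$
Its \emph{core} is $(\om_s,\dots,\om_{L-s})$. By \eqref{eq:pan} and \eqref{eq:mu}, the number of non-taut SAWs from any vertex is at most
$$
2\sum_{t=s}^Le^{C(2\rho+1)}z^{-t}\si_{L-t}\le\mu^L(z\mu)^{-\eps L}e^{o(L)}\le\tfrac12\mu^L
$$
for large $L$.

A \emph{block} is a triple $(x,\om,y)$ in which $\om$ is taut, $x,y\in O$, and $d(x,\om_0)$, $d(\om_L,y)\le R$. The number $N$ of blocks from $x$ does not depend on $x\in O$, and $N\ge\frac12\mu^L$. By reversal, there are as many blocks from $x$ to $y$ as from $y$ to $x$.

For $x,u\in O$, let $f(x,u)$ count the blocks from $x$ whose SAW passes within distance $R$ of $u$. Then $\sum_uf(x,u)\le CLN$. By \eqref{eq:mtp},
\begin{equation}\label{eq:through}
\text{each vertex of $G$ lies on the SAW of at most $CLN$ blocks.}
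\end{equation}

Let $Q$ be the lazy random walk on $F$ that moves to each $X$-neighbour in $F$ with probability $1/(2\Delta)$, where $\Delta$ is the degree of $X$. We build a random walk $W$ on $G$ in $M$ rounds. Let $x_1$ be uniform on $F$. Round $i$ starts at $x_i$ and has two stages.
\begin{itemize}
\item[1.] Choose a block $(x_i,\om^i,y)$ uniformly at random. If $y\in F$, put $y_i=y$, and let $A_i$ be the walk from $x_i$ to $y_i$ obtained by attaching geodesics to the two ends of $\om^i$. Otherwise the block is \emph{rejected}, and we put $y_i=x_i$ and $A_i=(x_i)$.
\item[2.] Run $Q$ for $r$ steps from $y_i$, arriving at $x_{i+1}$. Replace each step by a geodesic of $G$ to obtain a walk $A_i'$.
\end{itemize}
Let $W_i$ be $A_i$ followed by $A'_i$, and let $W$ be the concatenation of $W_1,\dots,W_M$. Note that $|W_i|\le L+2\rho$. All the transition matrices involved are symmetric, so each $x_i$ is uniform on $F$.

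Rounds $i<j$ are said to \emph{clash} if either $j=i+1$ and $W_j$ meets $A_i$, or $j\ge i+2$ and $W_j$ meets $W_i$. Round $k$ is \emph{bad} if its block is rejected, or if $i\le k\le j$ for some clashing pair $i<j$. Otherwise it is \emph{good}.

\begin{lemma}\label{lem:bad}
If $L$ is large, and $\eta$ is small enough given $L$, then with probability at least $\frac12$ there are at most $\eps M$ bad rounds.
\end{lemma}

\begin{proof}
A vertex of $W_j$ lies either on $\om^j$, or within distance $2R+1$ of one of the $r+2$ positions in $F$ taken during round $j$. By \eqref{eq:through} and double stochasticity,
$$
\sum_{x\in F}\PP(u\in W_j\mid x_j=x)\le CL,\qquad u\in V.
$$
Let $i<j$. Condition on the process up to the end of $A_i$ if $j=i+1$, and up to the end of $W_i$ otherwise. At least $\frac12r(j-i)$ further steps of $Q$ are made before $x_j$ is reached. By Lemma \ref{lem:folner}(b), we may apply Lemma \ref{lem:nash} with $D=6$ to the conditional law of $x_j$. On summing over the vertices $u$ of $A_i$ or $W_i$, we find that
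$$
\PP(\text{$i$ and $j$ clash})\le CL^2\bigl(r^{-3}(j-i)^{-3}+|F|^{-1}\bigr).
$$

A block can be rejected only if $d_X(x_i,O\setminus F)\le L+2R$, and this has probability at most $\eta(\Delta+1)^{L+2R}$. A clash accounts for $j-i+1$ bad rounds. The expected proportion of bad rounds is therefore at most
$$
\eta(\Delta+1)^{L+2R}+CL^2r^{-3}+CL^2M^2|F|^{-1}.
$$
The second term is at most $CL^{-1/4}$, and the other two tend to $0$ with $\eta$. We make the total less than $\eps/2$ and use Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:core}
If round $i$ is good, the core of $\om^i$ is a subwalk of the loop-erasure of $W$.
\end{lemma}

\begin{proof}
We show that each time $t$ in the core is a cut time. Suppose $W$ visits the same vertex at times $a<b$ with $a\le t\le b$. Since round $i$ is good, both times belong to the portion of $W$ formed by $A'_{i-1}$, $A_i$, $A'_i$ (with $A_0'$ trivial). This portion consists of a walk staying within distance $\rho$ of $\om^i_0$, then the SAW $\om^i$, and then a walk staying within distance $\rho$ of $\om^i_L$. By tautness, the first of these avoids both $(\om^i_s,\dots,\om^i_L)$ and the third, and the third avoids $(\om^i_0,\dots,\om^i_{L-s})$. This is a contradiction.
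\end{proof}

Let $\sS$ be the set of SAWs that can arise as the loop-erasure of $W$ when at most $\eps M$ rounds are bad, and put $k=\lceil(1-\eps)M\rceil$. By Lemma \ref{lem:core}, each $\g\in\sS$ satisfies $k(L-2s)\le|\g|\le M(L+2\rho)$. For large $L$, it follows that
\begin{equation}\label{eq:length}
(1-4\eps)ML\le|\g|\le(1+\eps)ML.
\end{equation}

We bound the probability of obtaining a given $\g\in\sS$ with at most $\eps M$ bad rounds. There are at most $2^M$ choices of $k$ good rounds, and at most $\binom{2ML}k\le(CL)^M$ choices for the positions in $\g$ at which their cores begin. These choices determine the $k$ cores. At most $C\delta^{2s}$ blocks have a prescribed core. The probability is therefore at most $(CL)^M(C\delta^{2s}/N)^k$.

By Lemma \ref{lem:bad} and the bound $N\ge\frac12\mu^L$, we deduce that $|\sS|\ge\mu^{ML}e^{-C\eps ML}$ for large $L$. By \eqref{eq:length},
$$
\sum_{\g\in\sS}z^{|\g|}\ge\bigl(z\mu e^{-C\eps}\bigr)^{ML}\ge e^{M},
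$$
provided that $\eps$ was chosen with $z\mu e^{-C\eps}>1$ and $L$ is large.

On the other hand, each $\g\in\sS$ has both endvertices in $F$. By \eqref{eq:pan} and Lemma \ref{lem:folner}(c), the same sum is at most $|F|\exp(C|F|^{1/6})$. Since $M\ge|F|^{1/3}$, this is a contradiction for small $\eta$. In view of (A), the proof of Theorem \ref{thm:poly} is complete.\qed

\section{Proof of Theorem \ref{thm:height}}\label{sec:pf3}

The hypotheses apply equally to $h$ and $-h$. By \eqref{eq:neither}, it suffices to derive a contradiction from the assumption that $h$ is ballistic. If $G$ has polynomial growth, we first replace $\sH$ by its finite-index subgroup $\sH\cap\sH_0$. We then normalize $h$ so that \eqref{eq:kesten} holds.

An \emph{ascending piece} from $x\in O$ is an irreducible bridge $\g$ from $x$, chosen with probability $\mu^{-|\g|}$. A \emph{descending piece} from $x$ is the reversal of an irreducible bridge $\g$ that ends at $x$, chosen with the same weight. Here unimodularity is essential. By \eqref{eq:mtp}, the latter weights also sum to $1$, and every $\sH$-invariant function of $\g$ has the same law in the two cases. We write $\bar l$ and $\bar h$ for the mean length and span of a piece, both of which are finite.

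A \emph{strand} is a succession of random pieces of the same orientation. It is self-avoiding. The endvertices of its pieces, or \emph{joints}, form a Markov chain on $O$. The transition matrix is denoted $P$ in the ascending case, and it is the transpose $P^*$ in the descending case.

Let $i,k\in\{3n+1,\dots,4n\}$ and $j\in\{n+1,\dots,2n\}$ be independent and uniform. The \emph{folded walk} starts at $o$ and has three \emph{legs}, consisting of $i$ ascending, $j$ descending, and $k$ ascending pieces. Consecutive legs meet at a \emph{turn}. At each turn, we number the pieces of each adjacent leg $1,2,\dots$, moving away from the turn. Given $K<n/2$, the \emph{window} of a turn consists of the $2K$ pieces numbered at most $K$. Given also $K'$, the folded walk is called \emph{tidy} if:
\begin{itemize}
\item[(i)] any two intersecting pieces on different legs lie in the same window,
\item[(ii)] each window has length at most $K'$,
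\item[(iii)] the first and third legs have greater span than the second, and the total length is at most $11\bar ln$.
\end{itemize}
The theorem follows from the next two propositions, which are incompatible.

\begin{proposition}\label{prop:upper}
For all $K$, $K'$, there exists $C$ such that $\PP(\text{\rm tidy})\le C/n$.
\end{proposition}

\begin{proposition}\label{prop:lower}
There exist $K$, $K'$, $c$ such that $\PP(\text{\rm tidy})\ge cn^{-1/2}$ for infinitely many $n$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
By (iii), the loop-erasure $\g$ of a tidy walk is a bridge of length at most $Cn$. By (i), it is obtained by loop-erasing each window separately.

We count the tidy walks, with their turns marked, that give rise to $\g$. There are at most $Cn$ choices for the place in $\g$ where the second window begins. The first window begins at the first vertex of $\g$ of a certain height, and this height is within $JK'$ of the greatest height attained by $\g$ before the second window. There are thus boundedly many choices for this vertex. By (ii), there are boundedly many choices for the windows themselves. So $\g$ has at most $Cn$ pre-images, and each has probability at most $n^{-3}\mu^{-|\g|}$.

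By \eqref{eq:kesten}, the bridges from $o$ with any given number of irreducible factors have total weight $1$. Those of length at most $Cn$ therefore have total weight at most $Cn$, and the claim follows.
\end{proof}

For the proof of Proposition \ref{prop:lower}, put $U_m=\sum_{t\ge m}P^t$ and $U=U_0$.

\begin{lemma}\label{lem:green}
If the balls of $G$ have volume at least $cr^D$, then $U_m(x,y)\le Cm^{-(D-1)/2}$ for all $x,y\in O$ and $m\ge1$.
\end{lemma}

\begin{proof}
Let $Y$ be the transitive graph on $O$ whose edges join the endvertices of irreducible bridges of length at most $K_0$. Let $x$, $y$ be adjacent in $X$. Take a bridge of large span from some $x'$ to $x$, a geodesic from $x$ to $y$, and a bridge of large span from $y$ to some $y'$. The loop-erasure of their concatenation is a bridge from $x'$ to $y'$. For suitable $K_0$, it follows that $x$ and $y$ are at bounded distance in $Y$. Thus $Y$ is connected, and (C) applies to it with exponent $D$.

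Let $\widetilde P=\frac12(I+P)$. Since $\sum_{u\ge t}\binom ut2^{-u}=2$, we have
$$
U_m\le\tfrac12\sum_{u\ge m}\widetilde P^u=\widetilde P^mU.
$$
A descending strand has at most one joint at each height, so the sum of $U(w,y)$ over all $w$ of a given height is at most $1$.

Call a step of $\widetilde P$ \emph{short} if it stands still or uses a piece of length at most $K_0$. Condition on which steps are short and on the spans of the others. This expresses $\widetilde P^m$ as an average of products $T$ of $\sH$-invariant stochastic matrices. These are doubly stochastic by \eqref{eq:mtp}, and the short steps are diffusive on $Y$. Except with probability $e^{-cm}$, there are at least $m/4$ short steps. It suffices to prove in that case, for large $m$, that
\begin{equation}\label{eq:levels}
\sum_{t\in\ZZ}\ \sup_{w:h(w)=t}T(x,w)\le Cm^{-(D-1)/2}.
\end{equation}

Write $T=T_1T_2$, with at least $m/10$ short steps in each factor. By Lemma \ref{lem:nash}, the entries of $T_1$ and $T_2$ are at most $Cm^{-D/2}$. Their height increments have certain means $e_1$, $e_2$, and variances at most $Cm$. If $h(w)-h(x)=e_1+e_2+\tau$, then one of the two increments differs from its mean by at least $|\tau|/2$. By Chebyshev's inequality, together with \eqref{eq:mtp} in the case of $T_2$,
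$$
T(x,w)=\sum_uT_1(x,u)T_2(u,w)\le Cm^{-D/2}\min\{1,m/\tau^2\}.
$$
Summation over $\tau$ gives \eqref{eq:levels}.
\end{proof}

Let $\bub=\sum_yU(o,y)^2$. Then
$$
\bub\le2\sum_{m\ge0}\sum_yP^m(o,y)U_m(o,y)\le2\sum_{m\ge0}\sup_yU_m(o,y).
$$
Since $G$ is transient, (A) and Lemma \ref{lem:green} show that $\bub$ is finite unless $G$ has polynomial growth of degree $3$.

\begin{proof}[Proof of Proposition \ref{prop:lower} when $\bub<\oo$]
By \eqref{eq:mtp}, all rows and columns of $U_m$ have the same $\ell^2$ norm $u_m$. By dominated convergence, $u_m\to0$.

For a piece $\xi$, let $\widehat\xi$ be the set of vertices of $O$ within distance $R$ of $\xi$. Then $\EE|\widehat\xi|\le C$, and these sets intersect whenever the pieces do. Let $f(y,u)$ be the probability that $u\in\widehat\xi$ for a piece of given orientation from $y$. By \eqref{eq:mtp}, $\sum_yf(y,u)\le C$.

Consider two pieces of the folded walk, and let $T$ be the transition matrix of the pieces between them. They intersect with probability at most
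$$
\EE\sum_{u\in\widehat\xi}\sum_yT(x',y)f(y,u),
$$
where $\xi$ is a piece from $o$ with the orientation of the earlier one, and $x'$ is its last vertex. For any family of pairs on two given legs, the expected number of intersecting pairs is therefore at most $C$ times the supremum of the entries of $\sum T$.

Let $K$ be even. Pairs on adjacent legs that do not share a window have at least $K$ pieces between them. For the first and second legs, the second and third legs, and (after averaging over $j$) the first and third legs, the matrix $\sum T$ is bounded respectively by
$$
U_{K/2}U^*+UU^*_{K/2},\qquad U^*_{K/2}U+U^*U_{K/2},\qquad\frac1n\sum_{0\le a<4n}P^aU_n^*U.
$$
By the Cauchy--Schwarz inequality, (i) fails with probability at most $C(u_{K/2}+u_n)$. We choose $K$ large, and then choose $K'$ so that (ii) holds with probability close to $1$. The probability of (iii) tends to $1$ by the law of large numbers. Hence $\PP(\text{tidy})\ge\frac12$ for large $n$.
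\end{proof}

\emph{We assume henceforth that $\bub=\oo$}, so that $\Ga=\ZZ^3$ in (B). The \emph{shape} of a piece is its image under $\pr$, taken up to translation, together with its span. Shapes are $\sH$-invariant. Hence the pieces of the folded walk have independent shapes, and a piece read backwards has the shape-distribution of the opposite orientation. We work with these projections, noting that pieces with disjoint projections are disjoint.

The joints of a strand project to a random walk $S_t$, which we translate so that $S_0=0$. The fibres of $\pr$ have bounded size, so Lemma \ref{lem:green} gives
\begin{equation}\label{eq:Z3}
\sum_{t\ge m}\PP(S_t=y)\le\frac Cm,\qquad y\in\ZZ^3.
\end{equation}

\begin{lemma}\label{lem:miss}
Fix an integer $\lambda\ge2$. Take two independent projected strands with any orientations and any starting points. The probability that one of the pieces $m+1,\dots,\lambda m$ of the first meets one of the pieces $1,\dots,\lambda m$ of the second tends to $0$ as $m\to\oo$, uniformly in the starting points.
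\end{lemma}

\begin{proof}
Let $\sD$ be the set of differences $y'-y$, where $y$ and $y'$ range over two independent projected strands of $\lambda m$ pieces, both started at $0$. We claim that $\EE|\sD|=o(m^2)$. Reading a strand backwards only translates $\sD$, so we may take both strands to be ascending. Let their joints be $S_t$ and $S'_u$.

The kernel of $\phi$ has finite orbits, so the height of a vertex of $O$ is determined by its projection. The pairs $(t,u)$ with $S_t=S'_u$ therefore increase in both coordinates, and the two strands start afresh at each such pair. For infinite strands, the expected number of these pairs is at least $\bub=\oo$. Hence there is almost surely such a pair other than $(0,0)$.

Each value of $S'_u-S_t$, for $0\le t,u\le\lambda m$, is attained at a last pair. By the above, the probability that $(t,u)$ is last for its value tends to $0$ as $\lambda m-\max\{t,u\}\to\oo$. The expected number of values is thus $o(m^2)$. Pieces of length at most $l$ lie within distance $Cl$ of a joint, so that
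$$
\EE|\sD|\le Cl^3o(m^2)+Cm^2\sum_{|\g|>l}|\g|\mu^{-|\g|},
$$
where the sum is over irreducible bridges from $o$. The claim follows by \eqref{eq:kesten}.

For $m/2<t\le m$, the pieces $m+1,\dots,\lambda m$ are among the $\lambda m$ pieces that follow joint $t$. The probability in question is thus at most $\PP(S_t\in x+\sD)$, where $x$ is the difference of the starting points and $\sD$ is independent of $S_t$. Averaging over $t$ and using \eqref{eq:Z3}, we obtain the bound $Cm^{-2}\EE|\sD|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower} when $\bub=\oo$]
We begin with a single turn. \emph{Stage} $0$ consists of the pieces numbered at most $K$, and stage $s\ge1$ of those numbered in $(2^{s-1}K,2^sK]$. Stage $s$ \emph{succeeds} if:
\begin{itemize}
\item on each leg, its total span and total length lie between $0.9$ and $1.1$ times their means, and
\item when $s\ge1$, its projection on either leg avoids that of stages $s-1$ and $s$ on the other leg.
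\end{itemize}
Let $q_s$ be the probability that stages $0,\dots,s$ succeed, with $q_{-1}=1$. On this event, two of these stages whose indices differ by at least $2$ occupy disjoint ranges of height. Thus two pieces on different legs, both numbered at most $2^sK$, can meet only if both lie in the window.

By Lemma \ref{lem:miss} and the law of large numbers, we may fix $K$ so large that each stage $s$ fails with conditional probability at most $\frac1{20}$, whatever the shapes in stages $0,\dots,s-2$. Then $q_0\ge0.95$ and $q_s\ge q_{s-1}-\frac1{20}q_{s-2}$. By induction,
\begin{equation}\label{eq:q}
q_s\ge0.9\,q_{s-1},\qquad s\ge0.
\end{equation}

We return to the folded walk, and fix $i$, $j$, $k$. Put $K'=2.2\bar lK$, $m=2^{s-1}K$, and $n=\lambda m$, where $\lambda>5\bar h$ is a large integer. Let $\sE_s$ be the event that stages $0,\dots,s$ succeed at both turns. The two turns involve different pieces, so $\PP(\sE_s)=q_s^2$. Call a piece \emph{inner} if it is numbered at most $m$ at some turn, and \emph{free} otherwise. Condition on shapes of the inner pieces for which $\sE_{s-1}$ occurs. We shall bound the conditional probability that $\sE_s$ occurs but the walk is not tidy.

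Condition (ii) holds, and (iii) fails with probability $o(1)$ as $s\to\oo$. Consider (i). On $\sE_s$, we have dealt above with two pieces numbered at most $2m$ at the same turn. Pieces numbered at most $2m$ at different turns cannot meet, since each lies within height $2.2\bar hm$ of its turn and the turns differ in height by more than $\lambda m$. Heights also prevent an inner piece from meeting a piece numbered above $2m$ at the same turn. Two possibilities remain.

First, two free pieces on different legs may meet, with at least one of them numbered above $2m$. (For adjacent legs, we use the numbering at their common turn.) This has probability $o(1)$, by Lemma \ref{lem:miss} applied to the free parts of the two legs. For the first and third legs, we condition also on the second.

Secondly, an inner piece at one turn may meet a free piece of the leg not adjacent to that turn. With probability $1-o(1)$, the second leg has span at least $0.9\bar hn$, while the pieces numbered at most $n/2$ on the non-adjacent leg have total span at most $0.55\bar hn$. In that case, only pieces numbered above $n/2$ can reach the inner pieces in question. By \eqref{eq:Z3}, and given the other two legs, the probability that such a piece covers a given point of $\ZZ^3$ is at most $C/n$. The inner pieces contain at most $Cm$ vertices. This possibility therefore has probability at most $C/\lambda+o(1)$, with $C$ independent of $\lambda$.

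Fix $\lambda$ so that these probabilities sum to at most $\frac12$ for large $s$. By \eqref{eq:q},
$$
\PP(\text{tidy})\ge q_s^2-\tfrac12q_{s-1}^2\ge0.3\,(0.81)^s\ge cn^{-1/2}.
$$
This proves Proposition \ref{prop:lower}, and with it Theorem \ref{thm:height}.
\end{proof}

\end{document}
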